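\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{fact}[prop]{Fact}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{corollary}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[prop]{Definition}
\newcommand{\mypar}[1]{\paragraph{#1.}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ghd}{\textsc{ghd}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\eps}{\varepsilon}
\newcommand{\KL}[2]{D(#1\,\|\,#2)}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\ket}[1]{|#1\rangle}
\DeclareMathOperator{\R}{R}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\diag}{diag}

\title{\bf An Optimal Bit--Qubit Tradeoff for \textsc{Gap-Hamming-Distance}}
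\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Chakrabarti and Regev proved that \textsc{Gap-Hamming-Distance} on $n$-bit
strings requires $\Omega(n)$ bits of randomized communication. We show that
the same bound holds when the players may also use $O(\log n)$ qubits, either as
prior entanglement or as messages sent at arbitrary points of the protocol. With
$\omega(\log n)$ qubits the bound is false.

More generally, we determine the whole tradeoff. For every $q\ge0$, the least
total cost of a protocol that uses at most $q$ qubits is
\[
 \Theta\Big(\sqrt n+\frac{n}{1+q/\Lambda}\Big),\qquad
 \Lambda=\log\Big(2+\frac{n}{(q+1)^2}\Big).
\]

The lower bound rests on a decomposition of measures in Gaussian space into
pieces that approach a normal distribution unusually fast under noise. The upper
bound comes from a protocol that repeatedly discards half of the coordinates and
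cancels the sampling error in the phase of a single qubit.
\end{abstract}

\section{Introduction}

When the classical and quantum communication complexities of a problem differ, it
is natural to ask how much quantum help the players need before the classical
lower bound fails. Knowing the two complexities does not answer this. A few
entangled qubits can interact with a long classical conversation, and the
resulting protocol is too long for quantum lower bound methods and lacks the
rectangle structure used by classical ones. We answer the question for the
Gap-Hamming-Distance problem.

\mypar{The Problem and the Main Result}
In $\ghd_{n,t,g}$, Alice and Bob hold $n$-bit strings $x$ and $y$. The required
answer is $0$ when their Hamming distance is at most $t-g$, and $1$ when it exceeds
$t+g$. We write $\ghd$ for $\ghd_{n,n/2,\sqrt n}$. The main theorem of Chakrabarti
and Regev~\cite{CR} is that $\ghd$ has randomized complexity $\Omega(n)$.

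We give the players a budget of $q$ qubits, to be spent on prior entanglement and
quantum messages in any way they like. Classical and quantum messages may be
interleaved, and the number of rounds is unrestricted. The formal version of our
result is Theorem~\ref{thm:main}.

\begin{theorem}[Main Theorem, Informal]
With a budget of $q$ qubits, the number of bits and qubits needed to solve $\ghd$
is $\Theta\big(\sqrt n+n/(1+q/\Lambda)\big)$, where $\Lambda=\log(2+n/(q+1)^2)$.
\end{theorem}

The case $q=0$ is the theorem of~\cite{CR}, which we do not use in the proof. For
$q\le n^{1/2-\eps}$, with $\eps>0$ fixed, the answer is $\Theta(n/(1+q/\log n))$.
Thus the first $O(\log n)$ qubits save only a constant factor, while $K\log n$
qubits save a factor of $\Theta(K)$. At $q=\sqrt n$ the cost has fallen to
$\Theta(\sqrt n)$.

\mypar{Relation to Prior Work}
The problem is due to Indyk and Woodruff~\cite{IW}. After~\cite{CR}, simpler proofs
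of the linear bound were found by Vidick~\cite{Vid} and Sherstov~\cite{She}. The
bound was extended to information complexity~\cite{KLLRX,HLPS} and to inputs at
exactly prescribed distances~\cite{RY}. It has also been derived from Fourier
growth estimates~\cite{GSTW} and from a gap-majority lemma~\cite{SY}. All these
results concern classical protocols. In the other direction, it is observed
in~\cite{CR} that \cite{NW} and~\cite{BCW} give a protocol with
$O(\sqrt n\log n)$ qubits. Our protocol removes the logarithm, without prior
entanglement.

The closest work on limited quantum resources is that of Arunachalam and
Girish~\cite{AG}, who bound the Fourier growth of interactive protocols with $q$
entangled qubits. Their bound loses a factor $2^{O(q)}$. We know of no earlier
linear lower bound for $\ghd$ with unbounded $q$. Wu, Yang and Yao~\cite{WYY} prove
a lifting theorem for protocols in which a deterministic classical phase is
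followed by a quantum phase. That model does not allow interleaving, and
interleaving is what our protocol exploits.

\mypar{The Technique}
We run a protocol with $c$ bits and $q$ qubits on the signs of two correlated
Gaussian vectors. The probability of each transcript is an analytic function of
the correlation. After refining the transcripts, we show that on a small complex
disc this function is a Gaussian factor times a function bounded by $2^{O(q)}$. On
a much smaller disc the second factor is essentially a polynomial, of degree
$O(K)$ where $K=q/\log(c/q)$. Since the probabilities sum to one, the derivative of
the acceptance probability is $O(\sqrt{cK})$, whereas solving $\ghd$ requires
$\Omega(\sqrt n)$. This last step is analogous to the Bernstein inequality for
polynomials with few zeros in the disc~\cite{BE}.

The main work is in finding the Gaussian factor. We split the conditional law of
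each player's input into pieces that satisfy a strong data processing inequality
(compare~\cite{AhG,Eld}). For such a piece, the entropy relative to the Gaussian
with the same mean and covariance decays under noise like $s^{5/2}$, where $s$ is
the signal strength. The effect of the covariance is of order $s^2$. The gap
between these exponents produces the factor $\log(c/q)$. Our proof of the decay is
a second-order version of an argument of Fathi, Indrei and Ledoux~\cite{FIL}. We
also have each player announce a few statistics determined by the other's
distribution, a device used in~\cite{GSTW}.

The protocol accumulates $\ip{x,y}$ in the phase of one qubit. It uses the
angle-doubling idea with which Cirac, D\"ur, Kraus and Lewenstein~\cite{CDKL}
implement a weak two-qubit gate. We apply it to all coordinates at once, compress
the messages with a linear code, and finish classically.

\mypar{Data Stream Consequences}
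The standard reduction (see~\cite{IW,CR}) turns a $p$-pass algorithm that
approximates the number of distinct elements within $1\pm\eps$, using $s$ bits and
$r$ qubits of memory, into a protocol for $\ghd$ with $n=\Theta(\eps^{-2})$, $O(ps)$
bits and $O(pr)$ qubits. Hence the space bound $\Omega(\eps^{-2}/p)$ of~\cite{CR}
persists whenever $pr=O(\log(1/\eps))$.

\section{Hybrid Protocols, an Analytic Bound, and the Main Theorem}

\subsection{Preliminaries}

We identify strings with vectors in $\{\pm1\}^n$. The symbol $\log$ has base $2$.
Relative entropy $\KL{\cdot}{\cdot}$ and mutual information are in nats.

A \emph{$(c,q)$-protocol} may use public coins, arbitrary local quantum operations,
and an input-independent shared pure state of Schmidt rank at most $2^e$. In the
worst case it sends at most $c$ bits and at most $q-e$ qubits, in any order. For a
partial function $f$, put
\[
 \R^q(f)=\min\{c+q':\ q'\le q,\text{ and some $(c,q')$-protocol computes $f$
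 with error at most }1/3\}.
\]
Thus $\R^0$ is the usual randomized complexity.

Call a protocol \emph{$(c,q)$-normal} if it has no public coins, starts from a
state of Schmidt rank at most $2^q$, sends only classical messages of total length
at most $c$, and has an output determined by its transcript. By teleportation,
every $(c,q)$-protocol is a mixture of $(c+2q+1,q)$-normal protocols. In place of
the rectangle property we use the following entrywise expansion (compare~\cite{AG}).

\begin{fact}\label{fact:form}
Let $P_t(x,y)$ be the probability of transcript $t$ in a $(c,q)$-normal protocol.
Then
\[
 P_t(x,y)=e_t(x)f_t(y)\sum_l c_l\,a_{t,l}(x)\,b_{t,l}(y),
\]
where $e_t,f_t,c_l\ge0$, $\sum_te_t(x)f_t(y)=1$, $\sum_lc_l\le8^q$, and
$|a_{t,l}|,|b_{t,l}|\le1$.
\end{fact}
\begin{proof}
Let the shared state be $\Psi=\sum_{k\le d}\Psi_k\ket{kk}$, with $\Psi_k\ge0$ and
$d\le2^q$. Composing each player's operations along $t$ gives positive semidefinite
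$d\times d$ matrices with $P_t(x,y)=\ip{\Psi|E_t(x)\otimes F_t(y)|\Psi}$. Every
initial state leads to some transcript, so $\sum_tE_t(x)\otimes F_t(y)=\Id$. Take
$e_t=\tr E_t/d$ and $f_t=\tr F_t/d$, and expand in matrix entries. An entry of a
positive semidefinite matrix is at most its trace in modulus, and
$d^2\sum_{k,k'}\Psi_k\Psi_{k'}\le d^3$.
\end{proof}

Let $\gamma$ be the standard Gaussian measure on $\RR^n$, and let $H_k$ be the
orthonormal Hermite polynomials. For complex $|z|<1$, the Mehler kernel is
\[
 M_z(a,b)=\frac1{\sqrt{1-z^2}}\exp\frac{2zab-z^2(a^2+b^2)}{2(1-z^2)}
 =\sum_{k\ge0}z^kH_k(a)H_k(b).
\]
For vectors put $M_z(x,y)=\prod_iM_z(x_i,y_i)$. When $z$ is real, this is the
density of a $z$-correlated Gaussian pair with respect to $\gamma\times\gamma$, and
$\E_{\gamma\times\gamma}M_z^2=(1-z^2)^{-n}$. We use the parameter $\tau=z/(1-z^2)$.
Define
\[
 z(\tau)=\frac{2\tau}{1+\sqrt{1+4\tau^2}},\qquad\phi(\tau)=\tau z(\tau),\qquad
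 \psi(\tau)=\phi(\tau)-\tfrac12\ln(1+\phi(\tau)).
\]
These functions are holomorphic for $|\tau|<1/2$, where $|z(\tau)|\le2|\tau|$. Using
$\phi+\phi^2=\tau^2$, one finds
\begin{equation}\label{eq:mehler}
 \ln M_{z(\tau)}(a,b)=\tau ab-\tfrac12\phi(\tau)(a^2+b^2-2)-\psi(\tau),
 \qquad\tau\psi'(\tau)=\phi(\tau).
\end{equation}

\subsection{A Bernstein Inequality for Nearly Gaussian Likelihoods}

Until the proof of Theorem~\ref{thm:main}, the parameters satisfy
\begin{equation}\label{eq:par}
 c\ge2^{200}q,\qquad q\ge\log c\ge1,\qquad
 K:=\frac q{\log(c/q)},\qquad R:=(q/c)^{2/5}.
\end{equation}
Note that $1\le K\le q$.

\begin{theorem}\label{thm:bern}
Let $C\ge1$. Let $(p_i)$ be a finite family of functions that are nonnegative with
sum at most $1$ on $\RR$, and are holomorphic near the disc $|\tau|\le R$. Suppose
that $p_i(0)>0$ and
\begin{equation}\label{eq:gauss}
 |p_i(\tau)|\le2^{Cq}\,p_i(0)\,\big|e^{\lambda_i\tau+\kappa_i\tau^2}\big|
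 \qquad(|\tau|\le R),
\end{equation}
where $\lambda_i,\kappa_i$ are real and $|\kappa_i|\le Cc$. Then the sum $F$ of any
subfamily satisfies $|F(\tau)-F(-\tau)|=O_C(\tau\sqrt{cK})$ for all $\tau\ge0$.
\end{theorem}
\begin{proof}
Put $r=\sqrt{K/c}$ and $L=\lceil40(C+2)K\rceil$. Then $2r/R\le(q/c)^{1/20}\le1/2$.
Fix $i$, and let $G(\tau)=p_i(\tau)e^{-\lambda_i\tau-\kappa_i\tau^2}/p_i(0)$. By
Cauchy's estimates, on $|\tau|\le2r$ the function $G$ differs from its Taylor
polynomial of degree $L$ by at most
\[
 2^{Cq}(q/c)^{L/20}\le2^{Cq}\cdot2^{-(C+2)q}\cdot32^{-L}\le17^{-L}/4.
\]

Suppose $\lambda_i\ge0$; otherwise reflect $\tau$. Interpolate the Taylor polynomial
at the nodes $\tau_k=r(1+k/L)$, $0\le k\le L$. For $|\tau|\le r$, the moduli of the
Lagrange basis polynomials sum to at most
\[
 \sum_k\frac{(3r)^L}{(r/L)^Lk!\,(L-k)!}=\frac{(6L)^L}{L!}\le17^L.
\]
Hence $|G(\tau)|\le17^L\max_k|G(\tau_k)|+1/2$ for $|\tau|\le r$. Since $G(0)=1$, the
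first term is at least $1/2$, so $|G(\tau)|\le2\cdot17^L\max_k|G(\tau_k)|$.

Now $|e^{\lambda_i\tau}|\le e^{\lambda_i\tau_k}$ and $|\kappa_i|r^2\le CK$. For either
sign of $\lambda_i$ we therefore obtain
\[
 |p_i(\tau)|\le e^{O(K)}\sum_{k=0}^L\big(p_i(\tau_k)+p_i(-\tau_k)\big)
 \qquad(|\tau|\le r).
\]
Summing over $i$ gives $|F|\le e^{O(K)}$ on this disc, while $|F|\le1$ on its real
diameter.

In either half-disc, the harmonic measure of the circular arc, seen from a point
$|\tau|\le r/2$, is $O(|\mathrm{Im}\,\tau|/r)$. Since $\ln|F|$ is subharmonic,
$|F|=O(1)$ for $|\tau|\le r/(2K)$. Thus $|F'|=O(K/r)=O(\sqrt{cK})$ for
$|\tau|\le r/(4K)$. This proves the claim for $\tau\le r/(4K)$. For larger $\tau$ it
follows from $0\le F\le1$.
\end{proof}

\subsection{Application to GHD: the Main Theorem}

We extend a protocol to inputs in $\RR^n$ by running it on their vectors of signs.
The next lemma says that, apart from a small loss, every protocol can be refined to
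meet the hypotheses of Theorem~\ref{thm:bern}. Its proof occupies
Section~\ref{sec:gauss}.

\begin{lemma}\label{lem:refine}
For every $\delta>0$ there is $C$ with the following property. Given a
$(c,q)$-normal protocol satisfying~\eqref{eq:par}, there are finitely many functions
$P_i\ge0$ on $\RR^n\times\RR^n$, each attached to a transcript $t(i)$, such that
\begin{enumerate}
\item $\sum_{i:\,t(i)=t}P_i\le P_t$ for every $t$, and
 $\sum_i\E_{\gamma\times\gamma}P_i\ge1-\delta$;
\item the functions $p_i(\tau)=\E_{\gamma\times\gamma}[P_iM_{z(\tau)}]$ satisfy the
 hypotheses of Theorem~\ref{thm:bern}.
\end{enumerate}
\end{lemma}

\begin{prop}\label{prop:lower}
If a mixture of $(c,q)$-normal protocols satisfying~\eqref{eq:par} solves $\ghd$
with error at most $1/3$, then $n=O(cq/\log(c/q))$.
\end{prop}
\begin{proof}
We may assume that $n$ is large. Let $\tau_*=100/\sqrt n$ and $z_*=z(\tau_*)$. The
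signs of a $\pm z_*$-correlated Gaussian pair have correlation
$\pm\frac2\pi\arcsin z_*$, whose modulus is at least $50/\sqrt n$. By Chebyshev's
inequality, these two distributions give $0$-inputs and $1$-inputs, respectively,
with probability at least $0.99$. So some normal protocol in the mixture has
acceptance probabilities that differ by at least $0.31$ under them.

Apply Lemma~\ref{lem:refine} to this protocol, and let $F$ be the sum of the $p_i$
attached to accepting transcripts. By Cauchy--Schwarz, the mass lost under either
distribution is at most $\sqrt\delta\,(1-z_*^2)^{-n/2}=O(\sqrt\delta)$. For a small
absolute constant $\delta$, this gives $|F(\tau_*)-F(-\tau_*)|\ge0.3$.
Theorem~\ref{thm:bern} yields $n=O(cK)$.
\end{proof}

The matching protocol is constructed in Section~\ref{sec:protocol}.

\begin{prop}\label{prop:upper}
For $1\le K\le\sqrt n$, $\ghd$ can be solved without prior entanglement using
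$O(n/K)$ bits and $O(K\log(2+n/K^2))$ qubits.
\end{prop}

\begin{theorem}[Main Theorem]\label{thm:main}
Uniformly over integers $n\ge5$ and $q\ge0$,
\[
 \R^q(\ghd_{n,n/2,\sqrt n})=\Theta\Big(\sqrt n+\frac n{1+q/\Lambda}\Big),
 \qquad\Lambda=\log\Big(2+\frac n{(q+1)^2}\Big).
\]
\end{theorem}
\begin{proof}
For $n\ge5$ the problem is nontrivial, so we may assume that $n$ is large. Consider a
$(c_0,q_0)$-protocol with $q_0\le q$, and put $T=c_0+q_0+1$. For a large absolute
constant $C_0$, the pair $c=C_0T$, $q_1=\max\{q_0,\log c\}$
satisfies~\eqref{eq:par}, and the protocol is a mixture of $(c,q_1)$-normal ones.

If $q_1=\log c$, Proposition~\ref{prop:lower} gives $n=O(T)$. Otherwise it gives
$n=O(Tq_0/\log(2+T/q_0))$. As $q_0\le T$, this implies $T=\Omega(\sqrt n)$. In turn
$\log(2+T/q_0)=\Omega(\Lambda)$, and so $n=O(Tq/\Lambda)$. The lower bound follows in
both cases.

For the upper bound we may assume $q\le\lceil\sqrt n\,\rceil$, since beyond that the
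claimed bound is $\Theta(\sqrt n)$. Put $K=\eps q/\Lambda$ for a small constant
$\eps$. If $K<1$, Alice sends her input. Otherwise
$\log(2+n/K^2)=O(\Lambda\log(1/\eps))$. So for small enough $\eps$,
Proposition~\ref{prop:upper} uses at most $q$ qubits and $O(n\Lambda/q)$ bits.
\end{proof}

\section{Nearly Gaussian Pieces of a Measure}\label{sec:gauss}

We now prove Lemma~\ref{lem:refine}. Throughout, $Z$ denotes an independent sample
from $\gamma$, and $\|\cdot\|_F$ is the Frobenius norm.

\mypar{Standard Facts}
We use the following; see~\cite{BGL}.
\begin{itemize}
\item The entropy inequality $\E_\mu g\le\KL\mu\nu+\ln\E_\nu e^g$, with equality for
 $\mu\propto e^g\nu$.
\item The Gaussian Poincar\'e inequality $\Var_\gamma g\le\E_\gamma\|\nabla g\|^2$, and
 the bound $\ln\E_\gamma e^{\theta(g-\E g)}\le\theta^2/2$ for $1$-Lipschitz $g$.
\item Let $\xi$ have finite moments of all orders. For $0<s<1$, let $\mu_s$ be the law
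 of $\sqrt s\,\xi+\sqrt{1-s}\,Z$, and put $v=\nabla\ln(d\mu_s/d\gamma)$. Write
 $H(s)=\KL{\mu_s}\gamma$ and $J(s)=\E_{\mu_s}\|v\|^2$. Then $H(s)\le s\KL\xi\gamma$, and
 the de Bruijn and Bakry--\'Emery identities read
 \begin{equation}\label{eq:flow}
  sH'(s)=\tfrac12J(s),\qquad sJ'(s)=J(s)+\E_{\mu_s}\|\nabla v\|_F^2.
 \end{equation}
\end{itemize}

\subsection{Regular Measures}

An \emph{orthant measure} is a probability measure on $\RR^n$ whose density with
respect to $\gamma$ depends only on $\sign(x)$. We use the same letter for the measure
and this density. Fix $h=1/25$, and let $\mathcal T\alpha$ be the law of
$\sqrt h\,x+Z$ for $x\sim\alpha$.

\begin{definition}
An orthant measure $\alpha$ is \emph{regular} if
$\KL{\mathcal T\alpha'}{\mathcal T\alpha}\le2h\KL{\alpha'}\alpha$ for every orthant
measure $\alpha'\ll\alpha$.
\end{definition}

\begin{lemma}\label{lem:decomp}
Every orthant measure $\nu$ is a finite mixture $\sum_w\pi_w\alpha_w$ of regular
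measures with $\sum_w\pi_w\KL{\alpha_w}\gamma\le2\KL\nu\gamma$.
\end{lemma}
\begin{proof}
Put $\Phi(\alpha)=\KL{\mathcal T\alpha}{\mathcal T\gamma}-2h\KL\alpha\gamma$. This is
a continuous function on the finite-dimensional simplex of orthant measures. By
Carath\'eodory's theorem and compactness, some finite decomposition of $\nu$ into
orthant measures, with positive weights, maximizes $\sum_w\pi_w\Phi(\alpha_w)$.

The bound $H(s)\le s\KL\xi\gamma$, with $s=h/(1+h)$, gives
$\Phi(\alpha)\le-h\KL\alpha\gamma$. Therefore
\[
 h\sum_w\pi_w\KL{\alpha_w}\gamma\le-\sum_w\pi_w\Phi(\alpha_w)
 \le-\Phi(\nu)\le2h\KL\nu\gamma.
\]

Let $\alpha=\alpha_w$ and $\alpha'\ll\alpha$. For small $\eps>0$ we can write
$\alpha=\eps\alpha'+(1-\eps)\alpha''$, where $\alpha''$ is an orthant measure with
$\KL{\alpha''}\alpha=O(\eps^2)$. This further split changes $\Phi(\alpha)$ by
\[
 \eps\big[\KL{\mathcal T\alpha'}{\mathcal T\alpha}-2h\KL{\alpha'}\alpha\big]
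 +(1-\eps)\big[\KL{\mathcal T\alpha''}{\mathcal T\alpha}-2h\KL{\alpha''}\alpha\big].
\]
By maximality the change is not positive. Dividing by $\eps$ and letting $\eps\to0$
shows that $\alpha$ is regular.
\end{proof}

Let $x\sim\alpha$ have mean $m$ and covariance $\Sigma$. Given $\sign(x)$, the
coordinates of $x$ are independent half-normal variables of variance $1-2/\pi$. Hence
$\Sigma\succeq\Id/3$, and we may define
\[
 \xi=\Sigma^{-1/2}(x-m),\qquad u_s=\sqrt s\,\xi+\sqrt{1-s}\,Z.
\]

\begin{lemma}\label{lem:props}
If $\alpha$ is regular, then $\Id/3\preceq\Sigma\preceq4\,\Id$, and the following hold
for $0<s\le1/100$.
\begin{enumerate}
\item $\Var\E[g(u_s)\mid x]\le3h\Var g(u_s)$ whenever $g(u_s)$ is square integrable.
\item $\ln\E e^{\theta(g(u_s)-\E g(u_s))}\le2\theta^2$ for all $1$-Lipschitz $g$ and
 real $\theta$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $\sigma=\sign(x)$ and $u=\sqrt h\,x+Z$. Apply regularity to
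$\alpha'=(1+\eps a(\sigma))\alpha$, where $\E a=0$, and compare terms of order
$\eps^2$. This shows that $a\mapsto\E[a\mid u]$ has squared norm at most $2h$ on
functions of mean zero. The same holds for its adjoint, so
$\Var\E[g(u)\mid\sigma]\le2h\Var g(u)$.

For bounded $g$ we have $\nabla_x\E[g(u)\mid x]=\sqrt h\,\E[Zg(u)\mid x]$. By Bessel's
inequality, its squared norm is at most $h\Var(g(u)\mid x)$. Given $\sigma$, the vector
$x$ is a $1$-Lipschitz image of a standard Gaussian, so the Poincar\'e inequality
gives $\E\Var(\E[g(u)\mid x]\mid\sigma)\le h\Var g(u)$. Adding the two estimates, and
approximating in $L^2$, yields
\begin{equation}\label{eq:maxcor}
 \Var\E[g(u)\mid x]\le3h\Var g(u)
\end{equation}
for all square integrable $g$. For linear $g$ this says that each eigenvalue $\ell$ of
$\Sigma$ satisfies $h\ell\le3h(1+h\ell)$. Hence $\ell\le4$.

For $s\le1/100$ we have $(s/h)\Sigma^{-1}\preceq(1-s)\Id$. So $u_s$ can be generated
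from $u$ by adding independent Gaussian noise to
$\sqrt{s/h}\,\Sigma^{-1/2}(u-\sqrt h\,m)$. Part~(1) follows from~\eqref{eq:maxcor}. By
data processing, the regularity inequality also holds for the fixed channel
$x\mapsto u_s$.

For part~(2), assume $\E g(u_s)=0$. Put $\bar g=\E[g(u_s)\mid\sigma]$ and
$\mathcal L(\theta)=\ln\E e^{\theta g(u_s)}$. For
$\alpha'\propto e^{\theta\bar g}\alpha$, the entropy inequality and regularity give
\[
 \ln\E e^{\theta\bar g}=\E_{\alpha'}[\theta\bar g]-\KL{\alpha'}\alpha
 \le\frac{\mathcal L(2h\theta)}{2h}.
\]
Given $\sigma$, the vector $u_s$ is a $\sqrt2$-Lipschitz image of a standard Gaussian.
Therefore $\mathcal L(\theta)\le\theta^2+\mathcal L(2h\theta)/(2h)$. Iterating, and
using $\mathcal L(\theta)=O(\theta^2)$ near zero, we get
$\mathcal L(\theta)\le\theta^2/(1-2h)\le2\theta^2$.
\end{proof}

\subsection{Fast Convergence under Noise}

The following theorem is the heart of the lower bound. It is essential that the
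exponent of $s$ exceeds $2$ and that no constant depends on $n$.

\begin{theorem}\label{thm:decay}
Let $\alpha$ be regular with $\KL\alpha\gamma\le D$, and let $\tilde\xi$ be an
independent copy of $\xi$. For $0<s\le1/2000$,
\[
 \E M_s(\xi,\tilde\xi)\le\exp\big(O(1+s^{5/2}D)\big).
\]
\end{theorem}
\begin{proof}
Let $\mu_s$ be the law of $u_s$, with $v,H,J$ as in~\eqref{eq:flow}. The left-hand side
equals $\|d\mu_s/d\gamma\|_{L^2(\gamma)}^2$. We first bound the entropy and then pass to
this norm.

\emph{Entropy.} Let $s\le1/100$, and put $\Xi=\E\|\nabla v(u_s)\|_F^2$ and
$S=\E vv^{\mathsf T}$. Since $u_s$ has mean zero and identity covariance, integration
by parts gives $\E v=0$ and $\E\nabla v=-S$. Also
\[
 \nabla v(u_s)=-\frac s{1-s}\Id+\frac s{(1-s)^2}\,\mathrm{Cov}(\xi\mid u_s)
 \succeq-h\,\Id.
\]
Thus $0\preceq S\preceq h\,\Id$, and $\|\E\nabla v\|_F^2\le h\tr S=hJ$.

Given $x$, the vector $u_s$ is Gaussian with covariance $(1-s)\Id$. The Hermite
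expansion shows that
\[
 \Var(g\mid x)\le\tfrac12\big(\E[\|\nabla g\|^2\mid x]+\|\E[\nabla g\mid x]\|^2\big).
\]
Use this for each coordinate of $v$. Then apply Lemma~\ref{lem:props}(1) to the entries
of $v$ and of $\nabla v$. We obtain
\[
 J\le3hJ+\tfrac12\big(\Xi+\|\E\nabla v\|_F^2+3h\Xi\big)
 \le\tfrac72hJ+\tfrac12(1+3h)\Xi.
\]
As $h=1/25$, this implies $\Xi\ge\frac32J$.

By~\eqref{eq:flow}, $J(s)/s^{5/2}$ is nondecreasing. It follows that
$H(s)=\int_0^sJ(r)\,dr/(2r)\le J(s)/5$, so $H(s)/s^{5/2}$ is nondecreasing too. Finally
\begin{equation}\label{eq:pyth}
 \KL\alpha\gamma=\KL\alpha{N(m,\Sigma)}+\KL{N(m,\Sigma)}\gamma,
\end{equation}
and the first term is $\KL\xi\gamma$. Hence $H(s)\le(100s)^{5/2}D$ for $s\le1/100$.

\emph{The $L^2$ norm.} Let $s\le1/2000$, and let $g\ge0$ have
$\|g\|_{L^2(\gamma)}=1$. Put $Ug(u)=\E g(\sqrt{1/20}\,u+\sqrt{19/20}\,Z)$, so that
$\E_{\mu_s}g=\E_{\mu_{20s}}Ug$. Cauchy--Schwarz, applied to the likelihood ratio of two
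shifted Gaussians, gives Wang's Harnack inequality (see~\cite{BGL}):
\[
 Ug(u)\le\big(U(g^2)(u')\big)^{1/2}e^{\|u-u'\|^2/38}.
\]
Let $\Delta(u)$ be the distance from $u$ to the set $\{U(g^2)\le2\}$. Then
$Ug\le\sqrt2\,e^{\Delta^2/38}$. The set has Gaussian measure at least $1/2$, so
$\E_\gamma\Delta\le1$ by the Poincar\'e inequality. Gaussian concentration and the
entropy inequality give
\[
 \bar\Delta:=\E_{\mu_{20s}}\Delta\le1+\sqrt{2H(20s)}.
\]
Lemma~\ref{lem:props}(2) implies
$\E_{\mu_{20s}}e^{(\Delta-\bar\Delta)^2/19}\le(1-8/19)^{-1/2}\le2$. Therefore
$\E_{\mu_s}g\le2\sqrt2\,e^{\bar\Delta^2/19}$. Take the supremum over $g$ and use the
entropy bound.
\end{proof}

\subsection{Factoring the Mehler Kernel}

Next we separate the effect of the means and covariances of two regular measures from
everything else.

\begin{lemma}\label{lem:factor}
Let $\alpha,\beta$ be regular with $\KL\alpha\gamma,\KL\beta\gamma\le D$, where
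$D\ge1$. There is a factorization
\[
 M_{z(\tau)}(x,y)=e^{Q_\tau(x)+Q'_\tau(y)}N_\tau(x,y)
\]
in which $Q_\tau,Q'_\tau$ are holomorphic near $|\tau|\le1/16$, are real for real
$\tau$, and vanish at $\tau=0$. It has the following properties.
\begin{enumerate}
\item If $\KL\mu\gamma\le D$ and $|\tau|\le1/16$, then
 $\E_\mu|Q_\tau|+\E_\mu|Q'_\tau|=O(D)$.
\item If $|\tau|\le1/16000$ and $a,b$ are complex functions bounded by $1$, then
 \[
  \big|\E_{\alpha\times\beta}[a(x)b(y)N_\tau(x,y)]\big|
  \le\exp\big(O(1+|\tau|^{5/2}D)\big).
 \]
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\alpha,\beta$ have means $m,m'$ and covariances $\Sigma,\Sigma'$.
By~\eqref{eq:pyth}, $\|m\|^2+\tr\Sigma-n-\ln\det\Sigma\le2D$. Since the eigenvalues lie
in $[1/3,4]$, we get
\begin{equation}\label{eq:mom}
 \|m\|^2+\|\Sigma-\Id\|_F^2=O(D),\qquad\tr\Sigma=n+\ln\det\Sigma+O(D),
\end{equation}
and likewise for $\beta$.

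Take a singular value decomposition
$\Sigma^{1/2}\Sigma'^{1/2}=V\diag(d_i)V'^{\mathsf T}$. Then $d_i\in[1/3,4]$, and
Mirsky's inequality gives
$\sum_i(d_i-1)^2\le\|\Sigma^{1/2}\Sigma'^{1/2}-\Id\|_F^2=O(D)$. Put
\[
 \xi=V^{\mathsf T}\Sigma^{-1/2}(x-m),\qquad
 \xi'=V'^{\mathsf T}\Sigma'^{-1/2}(y-m'),\qquad
 N_\tau=\prod_iM_{z(\tau d_i)}(\xi_i,\xi'_i).
\]
We have $\sum_id_i\xi_i\xi'_i=\ip{x-m,y-m'}$. So by~\eqref{eq:mehler} the mixed terms
cancel in $\Gamma_\tau:=\ln M_{z(\tau)}-\ln N_\tau$, which is therefore a function of
$x$ plus a function of $y$. Split it as $Q_\tau(x)+Q'_\tau(y)$ with
$\E_\alpha Q_\tau=\E_\beta Q'_\tau$.

For part~(1), equations~\eqref{eq:mehler} and~\eqref{eq:mom} give
\[
 \E_{\alpha\times\beta}\Gamma_\tau
 =\sum_i\big[\psi(\tau d_i)-\psi(\tau)-\phi(\tau)\ln d_i\big]+O(D).
\]
Because $\tau\psi'=\phi$, each summand is $O((d_i-1)^2)$. Thus $\E_\alpha Q_\tau=O(D)$.
Up to an additive constant,
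\[
 Q_\tau(x)=\ip{\tau m'-Bm,x}+\tfrac12x^{\mathsf T}(B-\phi(\tau)\Id)x,\qquad
 B=\Sigma^{-1/2}V\diag(\phi(\tau d_i))V^{\mathsf T}\Sigma^{-1/2},
\]
where the pairing is bilinear. The linear coefficient has squared norm $O(D)$. The
matrix $B-\phi(\tau)\Id$ has operator norm $O(1)$ and squared Frobenius norm $O(D)$.
Diagonalizing the real and imaginary parts separately, we see that
\[
 \ln\E_\gamma\exp\big(\eps|Q_\tau-\E_\gamma Q_\tau|\big)=O(D)
\]
for a small absolute constant $\eps>0$. The entropy inequality now gives
$\E_\mu|Q_\tau-\E_\gamma Q_\tau|=O(D)$. Taking $\mu=\alpha$ shows that
$\E_\gamma Q_\tau=O(D)$, and part~(1) follows. The argument for $Q'$ is the same.

For part~(2), put $s=8|\tau|$, so that $|z(\tau d_i)|\le s$ for all $i$. Expand
$N_\tau$ in Hermite polynomials $H_k$, $k\in\mathbb N^n$. Termwise integration is
justified because $\sum_ks^{|k|}H_k(\xi)^2\le(1-s^2)^{-n/2}e^{s\|\xi\|^2}$ is
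integrable. By Cauchy--Schwarz, the square of the quantity in part~(2) is at most
\[
 \sum_ks^{|k|}\big|\E[a(x)H_k(\xi)]\big|^2\cdot\sum_ks^{|k|}\big|\E[b(y)H_k(\xi')]\big|^2.
\]
With tildes denoting an independent copy, the first sum is
$\E[a(x)\overline{a(\tilde x)}M_s(\xi,\tilde\xi)]\le\E M_s(\xi,\tilde\xi)$. The kernel
$M_s$ is rotation invariant, so Theorem~\ref{thm:decay} applies. It bounds the second
sum in the same way.
\end{proof}

\subsection{Refining a Protocol}

\begin{proof}[Proof of Lemma~\ref{lem:refine}]
Let $A=6/\delta$. Implied constants may depend on $A$. Draw $x,y$ independently from
$\gamma$, and let $t$ be the transcript. We refine $t$ and discard six events, each of
probability at most $1/A$ in this experiment.

\emph{Regular pieces.} The conditional laws $\nu_t$ of $x$ and $\nu'_t$ of $y$ are
orthant measures. Use Lemma~\ref{lem:decomp} to write
$\nu_t=\sum_w\pi_{t,w}\alpha_{t,w}$ and $\nu'_t=\sum_{w'}\pi'_{t,w'}\beta_{t,w'}$.
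Given $(x,y,t)$, draw $w$ with probability $\pi_{t,w}\alpha_{t,w}(x)/\nu_t(x)$, and
independently draw $w'$ in the same way from $y$. Put $j=(t,w,w')$,
$\alpha_j=\alpha_{t,w}$ and $\beta_j=\beta_{t,w'}$. Let $P_j(x,y)$ be the conditional
probability of $j$, and let $\mu_j$ be the law of $(x,y)$ given $j$.

The law of $x$ given $(t,w)$ is $\alpha_j$. Hence
$I(x;t,w)=\E\KL{\alpha_j}\gamma\le2I(x;t)\le2c$, and $I(x;w\mid t)\le I(x;t)\le c$. The
same holds for $y$. By the chain rule and the way $w,w'$ are drawn,
\[
 \E\KL{\mu_j}{\gamma\times\gamma}=I(x,y;j)
 \le I(x,y;t)+I(x;w\mid t)+I(y;w'\mid t)\le3c.
\]
Discard every $j$ for which
$\KL{\alpha_j}\gamma+\KL{\beta_j}\gamma+\KL{\mu_j}{\gamma\times\gamma}$ exceeds $D:=7Ac$.

\emph{Domination.} In the notation of Fact~\ref{fact:form}, let $\bar e_t=\E_\gamma e_t$
and $\bar f_t=\E_\gamma f_t$. We have $\E[e_t(x)/\nu_t(x)\mid t]\le\bar e_t$. Discard
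the event $e_t(x)>A\bar e_t\nu_t(x)$, and the analogous event for $y$. For each $j$, what
remains is a rectangle on which
\begin{equation}\label{eq:dom}
 P_j(x,y)=A^2\omega_j\,\alpha_j(x)\beta_j(y)\sum_lc_l\,a_l(x)b_l(y),
 \qquad\omega_j=\pi_{t,w}\pi'_{t,w'}\bar e_t\bar f_t,
\end{equation}
for some functions with $|a_l|,|b_l|\le1$. Note that $\sum_j\omega_j\le1$.

\emph{Cells.} Apply Lemma~\ref{lem:factor} to $\alpha_j,\beta_j$. Let $W(x)$ be the
average of $|Q_\tau(x)|$ over the circle $|\tau|=1/16$. Part~(1) of that lemma, applied
to the marginal of $\mu_j$, gives $\E[W(x)\mid j]=O(c)$. Discard the event that $W(x)$
exceeds $A$ times this bound, and do the same for $y$.

For the remaining $x$, the $k$th Taylor coefficient of $\tau\mapsto Q_\tau(x)$ is real
and is $O(16^kc)$. Partition these $x$ into $O((c/q)^2)$ cells by rounding the first two
coefficients to multiples of $q$. Since $cR^3\le q$, on each cell we have
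\begin{equation}\label{eq:cell}
 Q_\tau(x)=\lambda\tau+\kappa\tau^2+O(q)\qquad(|\tau|\le R),
\end{equation}
with real constants $\lambda$ and $\kappa=O(c)$. Partition the remaining $y$ in the same
way. Each $j$ then has at most $G=O((c/q)^4)=2^{O(q)}$ pairs of cells.

An index $i$ consists of $j$ and a pair of cells, and $P_i$ is $P_j$ restricted to their
product. Finally, discard every $i$ with $p_i(0)<\omega_j/(AG)$. This loses probability
at most $1/A$, so condition~(1) holds.

For each retained $i$, substitute~\eqref{eq:dom} and the factorization into $p_i(\tau)$.
Absorb the cell indicators, and the exponentials of the error terms in~\eqref{eq:cell},
into $a_l$ and $b_l$. Since $R^{5/2}D=O(q)$, Lemma~\ref{lem:factor}(2) gives
\[
 |p_i(\tau)|\le2^{O(q)}\omega_j\big|e^{\lambda_i\tau+\kappa_i\tau^2}\big|
 \qquad(|\tau|\le R),
\]
with real $\lambda_i$ and $\kappa_i=O(c)$. As $0<\omega_j\le AGp_i(0)$, this
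is~\eqref{eq:gauss}. The $p_i$ are holomorphic by dominated convergence. For real
$\tau$ they are nonnegative with sum at most $1$, because $M_{z(\tau)}$ is then a
probability density.
\end{proof}

\section{The Matching Protocol and Generalizations}\label{sec:protocol}

Alice keeps one qubit with basis $\ket a$, $a=\pm1$. To \emph{rotate it by $\varphi$}
means to apply $\ket a\mapsto e^{\ii a\varphi}\ket a$. The basic step rotates this qubit
by a randomly signed inner product, using far fewer qubits than there are coordinates.

\begin{lemma}\label{lem:half}
Let the players know a set $S$ of at most $m$ coordinates. Let $k\ge1$ be an integer and
$\theta$ a real number with $m\theta^2<k$. In the \emph{ideal step}, both players learn a
uniformly random $s\in\{\pm1\}^S$, and Alice's qubit is rotated by
$\theta\sum_{i\in S}s_ix_iy_i$. Using $O(k\log(2+m/k))$ bits and qubits, the players can
implement this step with error at most $2\sqrt{m\theta^2/k}$. The error is the operator
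norm distance between isometries that record all coins and outcomes.
\end{lemma}
\begin{proof}
Choose vectors $h_i\in\mathbb F_2^r$, $i\in S$, such that any set of at most $2k$ of
them is linearly independent. A greedy choice achieves $r=O(k\log(2+m/k))$. The sums
$h(T)=\sum_{i\in T}h_i$ with $|T|\le k$ are then distinct. Put
\[
 w_T=(\cos\theta)^{|S|-|T|}(\ii\sin\theta)^{|T|},\qquad\eta=\sum_{|T|>k}|w_T|^2.
\]
By Markov's inequality for the binomial distribution, $\eta\le m\theta^2/k$. Write
$x^T=\prod_{i\in T}x_i$. Controlled on her qubit being $\ket a$, Alice prepares the state
\[
 (1-\eta)^{-1/2}\sum_{|T|\le k}w_T\,a^{|T|}x^T\ket{h(T)}
\]
and sends it to Bob.

The public coins supply a uniform $s^0\in\{\pm1\}^S$. Bob multiplies $\ket{h(T)}$ by
$y^T(s^0)^T$, applies Hadamard gates, measures, and returns the outcome
$u\in\mathbb F_2^r$. Both players set $s_i=s_i^0(-1)^{\ip{u,h_i}}$. Given $s^0$, the
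outcome $u$ multiplies $\ket a$ by
\[
 2^{-r/2}(1-\eta)^{-1/2}\sum_{|T|\le k}w_T\,a^{|T|}x^Ty^Ts^T.
\]

If we drop the factor $(1-\eta)^{-1/2}$ and sum over all $T$, this becomes
$2^{-r/2}\exp(\ii a\theta\sum_is_ix_iy_i)$, which is the ideal step. For uniform
$(s^0,u)$ the string $s$ is uniform. So by Parseval's identity, the omitted terms have
norm $\sqrt\eta$. The normalizing factor adds an error of $1-\sqrt{1-\eta}\le\sqrt\eta$.
\end{proof}

Let $\rho=\ip{x,y}/n$.

\begin{lemma}\label{lem:phase}
Let $\Omega\ge1/2$ and $1\le K\le2\Omega$. Using $O(\Omega^2/K)$ bits and
$O(K\log(2+\Omega^2/K^2))$ qubits, Alice can produce a value in $\{\pm1\}$ whose
expectation is within $0.05$ of $\sin(\Omega\rho)$. If $K<2$, no qubits are sent.
\end{lemma}
\begin{proof}
Let $A$ be a large constant. The players publicly sample $N=\lceil A\Omega^2\rceil$
coordinates with replacement and treat them as a set $S_0$ of $N$ new coordinates. The
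average $\hat\rho$ of $x_iy_i$ over $S_0$ satisfies
$\E|\Omega(\hat\rho-\rho)|\le A^{-1/2}$. Put $J=\lfloor\log K\rfloor$ and
\[
 \theta_j=\frac{2^j\Omega}{2N},\qquad m_j=\frac{2N}{2^j},\qquad
 k_j=\lceil2^{(j+J)/2}\rceil.
\]

Alice starts with $(\ket1+\ket{-1})/\sqrt2$. For $j=0,\dots,J-1$, the players apply
Lemma~\ref{lem:half} with $S_j,m_j,k_j,\theta_j$, and set
$S_{j+1}=\{i\in S_j:s_i=-1\}$. Then Bob sends his bits on $S_J$, and Alice rotates by
$\theta_J\sum_{i\in S_J}x_iy_i$. If ever $|S_j|>m_j$, they stop and output $1$.

Suppose first that all steps are ideal. Step $j$ rotates by
\[
 \theta_j\sum_{i\in S_j}s_ix_iy_i
 =\theta_j\sum_{i\in S_j}x_iy_i-\theta_{j+1}\sum_{i\in S_{j+1}}x_iy_i,
\]
so the total rotation is exactly $\Omega\hat\rho/2$. Alice measures in the basis
$(\ket1\mp\ii\ket{-1})/\sqrt2$ and outputs $\pm1$ accordingly. The expectation is
$\sin(\Omega\hat\rho)$. Each $|S_j|$ is binomial with mean $N/2^j$. By Chebyshev's
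inequality, the probability of stopping early is at most
$\sum_{j\le J}2^j/N=O(1/A)$.

Since $m_j\theta_j^2/k_j\le2^{(j-J)/2}/(2A)$, the errors of the actual steps sum to
$O(A^{-1/2})$. Thus the expectation is as claimed when $A$ is large.

Finally, $k_j=O(2^{-(J-j)/2}K)$ and $m_j/k_j=O(2^{3(J-j)/2}\Omega^2/K^2)$. The steps
therefore cost $O(K\log(2+\Omega^2/K^2))$ bits and qubits in total, which is also
$O(\Omega^2/K)$. Bob's last message has at most $m_J=O(\Omega^2/K)$ bits.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:upper}]
The players must find the sign of $\rho$, given that $|\rho|\ge2/\sqrt n$. For
$0\le l\le L:=\lfloor\log\sqrt n\rfloor$, put $\Omega_l=2^{-l-1}\sqrt n$ and
$K_l=\max\{1,2^{-l}K\}$. By repeating Lemma~\ref{lem:phase} $O(l+1)$ times, Alice
estimates $\sin(\Omega_l\rho)$ within $0.1$, except with probability $2^{-l}/6$. She
takes the largest $l$ whose estimate has modulus at least $1/4$, and answers according
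to the sign of that estimate.

With probability at least $2/3$ all the estimates are accurate. Since
$\Omega_0|\rho|\ge1$ and $\Omega_L|\rho|\le1$, some $l_0$ has
$\Omega_{l_0}|\rho|\in[1/2,1]$. Its estimate has modulus at least
$\sin(1/2)-0.1>1/4$. So Alice's choice satisfies $l\ge l_0$. There
$\Omega_l|\rho|\le1$, and the estimate has the sign of $\rho$.

Level $l$ uses $O((l+1)2^{-l}n/K)$ bits and $O((l+1)2^{-l}K\log(2+n/K^2))$ qubits.
Summing over $l$ completes the proof.
\end{proof}

\subsection{Other Gap Sizes}

As in~\cite[Proposition~4.4]{CR}, the result extends to larger gaps by repeating
coordinates.

\begin{corollary}
For $\sqrt n\le g\le n/4$ and every $q\ge0$, the complexity $\R^q(\ghd_{n,n/2,g})$ is
given by the formula of Theorem~\ref{thm:main} with $n$ replaced by $n^2/g^2$.
\end{corollary}
\begin{proof}
Our protocol uses $n$ only through the promise on $|\rho|$, which is now
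$|\rho|\ge2g/n$. This gives the upper bound.

For the lower bound we may assume that $n/g$ is large. Take an instance of $\ghd$ of
length $n'=\lfloor n^2/(16g^2)\rfloor$, and repeat it $\lfloor n/n'\rfloor$ times. The gap
becomes at least $2g$. Pad to length $n$ with fixed coordinates, half of which (rounded
down) disagree. The threshold is then within $1/2$ of $n/2$, so a protocol for
$\ghd_{n,n/2,g}$ solves the instance.
\end{proof}

For $g<\sqrt n$ the lower bound of Theorem~\ref{thm:main} still holds, since shrinking
the gap only makes the problem harder. We do not determine the tradeoff in that range.

\end{document}
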